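\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}

\newcommand{\eps}{\varepsilon}
\newcommand{\zo}{\{0,1\}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\bx}{\bm{x}}
\newcommand{\by}{\bm{y}}
\newcommand{\bz}{\bm{z}}
\newcommand{\duc}{\mathsf{dist}_{\mathsf{UC}}}
\newcommand{\gap}{\mathrm{gap}}

\title{Nearly Optimal Testers for Intersecting and Union-Closed Families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chen, De, Li, Nadimpalli and Servedio (ITCS 2024) proved three lower bounds for non-adaptively testing whether $f:\zo^n\to\zo$ describes an intersecting family or a union-closed family. Their algorithms for both properties make $n^{O(\sqrt{n\log(1/\eps)})}$ queries. We give non-adaptive algorithms that essentially meet all three lower bounds:
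\begin{itemize}
\item Intersectingness has a two-sided tester with $n^{O(n^{1/4}/\sqrt\eps)}$ queries. For $\eps\ge1/\sqrt n$ the exponent is optimal up to a factor of $O(\log n)$.
\item Intersectingness has a one-sided tester with $2^{O(\sqrt{n\log(1/\eps)})}$ queries. The exponent is optimal up to a constant factor.
\item Union-closedness has a one-sided tester with $n^{O(\log(1/\eps))}$ queries, which is polynomial for constant $\eps$. For $\eps\geq 2^{-n^{0.49}}$ the exponent is optimal up to a constant factor.
\end{itemize}
We also extend the lower bounds to all smaller $\eps$, and we answer a question of Chen et al.\ on the locality of violations of union-closedness. Our method for the first result also estimates the distance to monotonicity to within $\pm\eps$ using $n^{O(n^{1/4}/\eps)}$ non-adaptive queries. For constant $\eps$ this nearly matches the known $2^{\Omega(n^{1/4})}$ lower bound.
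\end{abstract}

\section{Introduction}

Monotonicity is the standard example of a very large class of Boolean functions that is easy to test: $\tilde O(\sqrt n/\eps^2)$ non-adaptive queries suffice \cite{GGLRS,KMS}. In the language of set systems, the monotone functions are the upward-closed families. Chen, De, Li, Nadimpalli and Servedio \cite{CDLNS} asked how two other classical kinds of set system compare. A family is \emph{intersecting} if no two of its members are disjoint, and it is \emph{union-closed} if it contains the union of any two of its members.

They gave a non-adaptive one-sided tester with $n^{O(\sqrt{n\log(1/\eps)})}$ queries for each property. They also proved the following lower bounds for non-adaptive testers, where $c>0$ is a small absolute constant:
\begin{itemize}
\item[(L1)] $2^{\Omega(n^{1/4}/\sqrt\eps)}$ queries for two-sided testing of intersectingness, if $n^{-1/2}\le\eps<c$;
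\item[(L2)] $2^{\Omega(\sqrt{n\log(1/\eps)})}$ queries for one-sided testing of intersectingness, if $2^{-n}\le\eps<c$;
\item[(L3)] $n^{\Omega(\log(1/\eps))}$ queries for two-sided testing of union-closedness, if $2^{-n^{0.49}}\le\eps<c$.
\end{itemize}
For constant $\eps$, the two-sided complexity of intersectingness was thus between $2^{\Omega(n^{1/4})}$ and $2^{\tilde O(\sqrt n)}$. That of union-closedness was between $n^{\Omega(1)}$ and $2^{\tilde O(\sqrt n)}$. We know of no later improvement to these bounds.

\medskip\noindent{\bf This Work.} We show that (L2) and (L3) are tight, and that (L1) is tight up to a logarithmic factor in the exponent.

\subsection{Main Results}

Throughout, $n$ is sufficiently large, $2^{-n}\le\eps\le1/2$, and $\log$ is to base $2$.

\medskip\noindent{\bf Positive Results: Intersectingness.} Our first tester is the counterpart of (L1), including its dependence on $\eps$.

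\begin{theorem}[Two-sided tester for intersectingness]\label{thm:two}
Intersectingness has a non-adaptive $\eps$-tester that makes $n^{O(n^{1/4}/\sqrt\eps)}$ queries.
\end{theorem}

For constant $\eps$, (L2) says that this is far too few queries to find a violation non-adaptively. The next two theorems show that (L2) is tight and that it fails for adaptive testers.

\begin{theorem}[One-sided tester for intersectingness]\label{thm:one}
Intersectingness has a non-adaptive one-sided $\eps$-tester that makes $2^{O(\sqrt{n\log(1/\eps)})}$ queries.
\end{theorem}

\begin{theorem}[Adaptivity helps]\label{thm:adaptive}
Intersectingness has an adaptive one-sided $\eps$-tester that makes $2^{O(n^{1/4}\log^2n/\sqrt\eps)}$ queries.
\end{theorem}

The method behind Theorem~\ref{thm:two} also applies to tolerant monotonicity testing.

\begin{theorem}[Distance to monotonicity]\label{thm:tol}
There is a non-adaptive algorithm that makes $n^{O(n^{1/4}/\eps)}$ queries to $f$ and, with probability at least $9/10$, estimates the distance from $f$ to monotonicity to within $\pm\eps$.
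\end{theorem}

The best earlier upper bound we know is $2^{\tilde O(\sqrt n/\eps)}$, which comes from agnostic learning (see \cite{LV}). For small constant $\eps$, non-adaptive algorithms need $2^{\Omega(n^{1/4})}$ queries \cite{CDLNSb}.

\medskip\noindent{\bf Positive Results: Union-Closedness.}

\begin{theorem}[Tester for union-closedness]\label{thm:uc}
Union-closedness has a non-adaptive one-sided $\eps$-tester that makes $(2n/\log(1/\eps))^{O(\log(1/\eps))}$ queries.
\end{theorem}

A \emph{violating triple} is a triple $(x,y,x\cup y)$ with $f(x)=f(y)=1$ and $f(x\cup y)=0$. Its \emph{locality} is $|x\triangle y|$. The closing question of \cite{CDLNS} asks how small a locality one can guarantee in a function that is far from union-closed. We answer it up to an additive constant.

\begin{theorem}[Locality of violations]\label{thm:loc}
Every function that is $\eps$-far from union-closed has a violating triple of locality at most $2\log(1/\eps)+2$. If $\eps\le1/32$ and $n\ge\eps^{-1}\log(1/\eps)$, then some such function has no violating triple of locality less than $2\log(1/\eps)-8$.
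\end{theorem}

\noindent{\bf Negative Results: Small $\eps$.} Simple variants of the constructions in \cite{CDLNS} handle small $\eps$.

\begin{theorem}[Two-sided lower bounds]\label{thm:lb}
A non-adaptive two-sided $\eps$-tester must make
\begin{itemize}
\item[(a)] $2^{\Omega(\sqrt{n\log(1/\eps)})}$ queries to test intersectingness, if $\eps\le n^{-0.51}$;
\item[(b)] $(2n/\log(1/\eps))^{\Omega(\log(1/\eps))}$ queries to test union-closedness, if $\eps\le1/n$.
\end{itemize}
\end{theorem}

Together with (L1)--(L3), these results determine the non-adaptive query complexity $q$ as follows.
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{llll}
Property & Error & Range & $\log q$\\\hline
union-closed & either & all $\eps<c$ & $\Theta\big(\log(1/\eps)\cdot\log(2n/\log(1/\eps))\big)$\\
intersecting & one-sided & all $\eps<c$ & $\Theta(\sqrt{n\log(1/\eps)})$\\
intersecting & two-sided & $n^{-1/2}\le\eps<c$ & $\Omega(n^{1/4}/\sqrt\eps)$ and $O(n^{1/4}\log n/\sqrt\eps)$\\
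intersecting & two-sided & $n^{-0.51}<\eps<n^{-1/2}$ & $\Omega(\sqrt n)$ and $O(\sqrt{n\log n})$\\
intersecting & two-sided & $\eps\le n^{-0.51}$ & $\Theta(\sqrt{n\log(1/\eps)})$
\end{tabular}
\end{center}
We do not close the logarithmic gaps in the third and fourth rows, and we prove no lower bounds for adaptive testers; see Section~\ref{sec:disc}.

\subsection{Techniques}

\noindent{\bf Two-Sided Testing.} A function $f$ is intersecting exactly when some monotone function is $1$ on the members of $f$ and $0$ on their complements. We relax this condition to a convex energy on real-valued functions. A directed Poincar\'e inequality shows that the energy is always $\Omega(\eps)$ when $f$ is $\eps$-far from intersecting.

If $f$ is intersecting, then a monotone Boolean function has energy zero. That function has total influence $O(\sqrt n)$, so its Sobolev norm is $O(n^{1/4})$. The energy is $O(1)$-smooth in the same norm. Hence $k$ steps of accelerated gradient descent bring the energy down to $O(\sqrt n/k^2)$, and $k=O(n^{1/4}/\sqrt\eps)$ steps separate the two cases. A Sobolev gradient is an ordinary gradient averaged over random noise, and $O(n^3)$ fixed noise vectors suffice for this average. So one value of the $k$-th iterate depends on only $n^{O(k)}$ values of $f$.

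\medskip\noindent{\bf One-Sided Testing.} For Theorem~\ref{thm:one} we show that a large matching of violating pairs forces many more violating pairs. We take a distribution on violating pairs that maximizes entropy, and we interpolate between the two ends of a random pair. Convexity of entropy along the interpolation shows that, given one end, the other end is well spread out.

\medskip\noindent{\bf Union-Closedness.} Suppose that there are no violations of locality at most $2k$. A member of the family may be the bottom of a $k$-dimensional subcube that contains no other member. Such subcubes are disjoint, so these members make up at most a $2^{-k}$ fraction of the cube. We show that every point above any other member has a member fewer than $k$ steps below it. Local union-closedness then propagates upward. Monotonicity correction makes this argument robust to a few local violations.

\subsection{Related Work}

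The directed Poincar\'e inequality that we use is due to Fei and Ferreira Pinto \cite{FF}; see \cite{GGLRS,KMS,Fer} for its predecessors. Accelerated gradient descent is due to Nesterov \cite{Nes}, and our sampled preconditioner is an Alon--Roichman argument \cite{AR}. Simulating a local iterative algorithm with queries goes back to Parnas and Ron \cite{PR}. Nadimpalli and Patel \cite{NP} obtained a square-root saving in the exponent for tolerant junta testing by a different method.

The interpolation in Section~\ref{sec:one} is a zero-temperature Schr\"odinger bridge in the sense of L\'eonard \cite{Leo}. Samson \cite{Sam} proved convexity of entropy along such bridges on the hypercube, and Lemma~\ref{lem:convex} is a version of his estimates. Claim~\ref{cl:few} is a relative of the observation, used by Karpas \cite{Kar}, that a non-member of a union-closed family has at most one lower neighbor in the family.

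Since \cite{CDLNS}, Haviv and Parnas \cite{HP} have studied intersectingness of uniform families, and Naik \cite{Nai} has studied union-closedness testing from quantum examples. In contrast with Theorem~\ref{thm:uc}, Palit and Yoshida \cite{PY} showed that testing submodularity takes $2^{\Omega(\sqrt n)}$ queries for constant $\eps$.

\section{Preliminaries}

We identify strings in $\zo^n$ with subsets of $[n]$. We write $\overline x$ for the complement of $x$, $z\pm i$ for $z$ with the element $i$ added or removed, and $[x,y]=\{z:x\le z\le y\}$. Random variables are in boldface. Distances, expectations, the inner product $\langle u,v\rangle=\E[uv]$ and the norms $\|\cdot\|=\|\cdot\|_2$ and $\|\cdot\|_1$ refer to the uniform distribution unless we say otherwise. For real $t$, let $t_\pm=\max(\pm t,0)$.

\subsection{Violating Pairs}

Given $f$, let $A=f^{-1}(1)$ and $B=\{\overline x:x\in A\}$. A \emph{violating pair} is a pair $(x,y)\in A\times B$ with $x\le y$. Thus $f$ is intersecting if and only if it has no violating pair. In particular, $\emptyset$ belongs to no intersecting family.

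\begin{fact}[cf.\ \cite{CDLNS}]\label{fact:match}
If $f$ is $\eps$-far from intersecting, then it has at least $\eps2^n$ violating pairs with distinct first coordinates and distinct second coordinates.
\end{fact}

\begin{proof}
Take a maximal matching in the disjointness graph on $A$, allowing a loop at $\emptyset$. Deleting the matched vertices leaves an intersecting family, so there are at least $\eps2^n$ of them. For each matched $x$ with partner $x'$, take the pair $(x,\overline{x'})$.
\end{proof}

\subsection{The Directed Poincar\'e Inequality}

For $u:\zo^n\to\R$ let $D_iu(x)=(u(x^{i\to1})-u(x^{i\to0}))/2$, and let $\chi_i(x)=2x_i-1$. If $g$ does not depend on $x_i$, then $\langle g,D_iu\rangle=\langle\chi_ig,u\rangle$. Define
\[
\|u\|_*^2=\|u\|^2+\sum_i\|D_iu\|^2=\sum_{S\subseteq[n]}(1+|S|)\widehat u(S)^2,
\qquad
\En(u)=\sum_i\|(D_iu)_-\|^2 .
\]
If $u$ takes values in $[0,1]$, then by Cauchy--Schwarz
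\begin{equation}\label{eq:inf}
\sum_i\E[D_iu]=\Big\langle u,\sum_i\chi_i\Big\rangle\le\sqrt n .
\end{equation}
A monotone Boolean function $g$ has $(D_ig)^2\le D_ig$, and so $\|g\|_*^2\le2\sqrt n$.

We include a proof of the next lemma in order to fix the normalization.

\begin{lemma}[\cite{FF}]\label{lem:poincare}
For every $u:\zo^n\to\R$ there is a monotone $v:\zo^n\to\R$ with $\|u-v\|^2\le\En(u)$.
\end{lemma}

\begin{proof}
For any function $h$, put $g_i=(D_ih)_-$, so that $\nabla\En(h)=-2\sum_i\chi_ig_i$. For $i\ne j$ we have $\langle\chi_ig_i,\chi_jg_j\rangle=\E[D_jg_i\cdot D_ig_j]$. This is nonnegative, because each factor is either zero or opposite in sign to $D_iD_jh$. Hence $\|\nabla\En(h)\|^2\ge4\En(h)$. Equivalently, $\|\nabla\sqrt{\En}\|\ge1$ wherever $\En>0$.

Fix $\theta\in(0,1)$ and let $h$ minimize $\sqrt{\En(h)}+\theta\|h-u\|$. If $\En(h)$ were positive, a small step against $\nabla\En(h)$ would decrease this quantity. So $h$ is monotone, and $\theta\|h-u\|\le\sqrt{\En(u)}$. Now let $\theta\to1$.
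\end{proof}

Rounding $v$ at $1/2$ recovers the following fact. An edge $(z,z+i)$ is \emph{violated} by a family $R$ if $z\in R$ and $z+i\notin R$.

\begin{fact}[\cite{GGLRS}]\label{fact:edge}
If $R\subseteq\zo^n$ violates $N$ edges, then some upward-closed family $U$ has $|R\triangle U|\le2N$.
\end{fact}

\section{Upper Bounds for Testing Intersecting Families}

\subsection{Minimizing an Energy with Few Queries}

We consider functionals of the form
\begin{equation}\label{eq:J}
J(u)=\E_{\bx}\big[\psi_{\bx}(u(\bx))\big]+\En(u)+\eta\|u\|_*^2,\qquad 0\le\eta\le1 .
\end{equation}
Here each $\psi_x:\R\to[0,\infty)$ is a convex function determined by $f(x)$ and $f(\overline x)$. We require that $\psi_x'$ is $4$-Lipschitz and that $\psi_x(0),|\psi_x'(0)|\le4$. Then $J$ is convex, with
\begin{equation}\label{eq:grad}
\nabla J(u)(x)=\psi_x'(u(x))-2\sum_i\chi_i(x)(D_iu(x))_-+2\eta\Big(u(x)+\sum_i\chi_i(x)D_iu(x)\Big),
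\end{equation}
and for all $u$ and $h$,
\begin{equation}\label{eq:smooth}
J(u+h)\le J(u)+\langle\nabla J(u),h\rangle+3\|h\|_*^2 .
\end{equation}

The first step is to replace $\|\cdot\|_*$ by an equivalent norm in which gradients can be computed locally.

\begin{lemma}\label{lem:P}
Let $M=8(n+1)^3$. There are $\xi_1,\dots,\xi_M\in\zo^n$ such that the operator $Pu(x)=\frac1M\sum_ju(x\oplus\xi_j)$ is positive definite, and the inner product $\langle u,v\rangle_P=\langle u,P^{-1}v\rangle$ satisfies
\[
\tfrac12\|u\|_*^2\le\|u\|_P^2\le2\|u\|_*^2\qquad\text{for all }u.
\]
\end{lemma}

\begin{proof}
The operator $P$ is diagonal in the Fourier basis, with eigenvalues $\lambda_S=\frac1M\sum_j(-1)^{|\xi_j\cap S|}$. Draw the $\xi_j$ independently as follows: choose $\bm\rho$ uniformly from $[0,1]$, and set each bit to $1$ independently with probability $(1-\bm\rho)/2$. The expectation of $\lambda_S$ is $\int_0^1\rho^{|S|}d\rho=1/(1+|S|)$. By Hoeffding's inequality, $\lambda_S$ deviates from this by more than $1/(2(n+1))$ with probability at most $2e^{-(n+1)}$. By a union bound, some choice has $\frac12\le(1+|S|)\lambda_S\le\frac32$ for every $S$.
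\end{proof}

Fix such a $P$. Let $\theta_0=1$, and define $\theta_{t+1}\in(0,1)$ by $(1-\theta_{t+1})/\theta_{t+1}^2=1/\theta_t^2$. By induction, $1/(t+1)\le\theta_t\le2/(t+2)$. Starting from a function $u_0$ and $s_0=u_0$, we run Nesterov's method \cite{Nes}:
\[
v_t=(1-\theta_t)u_t+\theta_ts_t,\qquad G_t=P\nabla J(v_t),\qquad
u_{t+1}=v_t-\frac{G_t}{12},\qquad s_{t+1}=s_t-\frac{G_t}{12\theta_t}.
\]

\begin{lemma}\label{lem:solver}
For every $k\ge1$ the following hold.
\begin{enumerate}
\item $J(u_k)\le J(w)+48\|w-u_0\|_*^2/k^2$ for every $w:\zo^n\to\R$.
\item The value $u_k(x)$ can be computed from the values of $f$ and $u_0$ at $n^{O(k)}$ points. These points depend only on $n$, $k$ and $x$.
\item If $u_0=0$ and $k\le n$, then $\|u_k\|_\infty\le n^{O(k)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first item is the standard analysis. We have $\langle\nabla J(v_t),h\rangle=\langle G_t,h\rangle_P$ and $3\|h\|_*^2\le6\|h\|_P^2$. So \eqref{eq:smooth} and convexity give, for every function $p$,
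\[
J(u_{t+1})\le J(v_t)-\tfrac1{24}\|G_t\|_P^2\le J(p)+\langle G_t,v_t-p\rangle_P-\tfrac1{24}\|G_t\|_P^2 .
\]
Take $p=(1-\theta_t)u_t+\theta_tw$, so that $v_t-p=\theta_t(s_t-w)$. Using convexity again,
\[
J(u_{t+1})-J(w)\le(1-\theta_t)\big(J(u_t)-J(w)\big)+6\theta_t^2\big(\|s_t-w\|_P^2-\|s_{t+1}-w\|_P^2\big).
\]
After division by $\theta_t^2$ these inequalities telescope to $J(u_k)-J(w)\le6\theta_{k-1}^2\|u_0-w\|_P^2$. This implies the first item.

By \eqref{eq:grad}, $G_t(x)$ is determined by $v_t$ at the points $x\oplus\xi_j$ and their neighbors, together with $f$ at the points $x\oplus\xi_j$ and their complements. These are $O(n^4)$ points, so the second item follows by induction. Finally, $\|G_t\|_\infty=O(n)(1+\|v_t\|_\infty)$, and $1/\theta_t\le n$ for $t<n$. This gives the third item.
\end{proof}

\begin{proposition}\label{prop:est}
Let $\eta=0$ and $k\ge1$. There is a non-adaptive algorithm that makes $n^{O(k)}$ queries and outputs a number $\bm{\widehat J}$ such that, with probability at least $9/10$,
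\[
\inf_uJ(u)-\frac1{k^2}\ \le\ \bm{\widehat J}\ \le\ \min_{g\text{ monotone Boolean}}J(g)+\frac{100\sqrt n}{k^2}.
\]
\end{proposition}

\begin{proof}
If $k>n$, read all of $f$ and output $\inf J$. Otherwise take $u_0=0$. The number $J(u_k)$ is the mean over $x$ of $\psi_x(u_k(x))+\sum_i(D_iu_k(x))_-^2$. By Lemma~\ref{lem:solver}, this quantity lies in $[0,n^{O(k)}]$ and can be evaluated with $n^{O(k)}$ non-adaptive queries. Its average over $n^{O(k)}$ random points is within $1/k^2$ of $J(u_k)$ with probability at least $9/10$. For every monotone Boolean $g$ we have $\inf J\le J(u_k)\le J(g)+96\sqrt n/k^2$, since $\|g\|_*^2\le2\sqrt n$.
\end{proof}

\subsection{The Two-Sided Tester}\label{sec:two}

In \eqref{eq:J} we now take
\begin{equation}\label{eq:psi}
\psi_x(t)=\mathbf 1_A(x)(1-t)^2+\mathbf 1_B(x)t^2 .
\end{equation}

\begin{lemma}\label{lem:far}
If $f$ is $\eps$-far from intersecting, then $J(u)\ge\eps/8$ for every $u$.
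\end{lemma}

\begin{proof}
Let $v$ be given by Lemma~\ref{lem:poincare}. A violating pair $(x,y)$ has $v(x)\le v(y)$, and so $(1-v(x))^2+v(y)^2\ge1/2$. By Fact~\ref{fact:match}, $\E[\psi_{\bx}(v(\bx))]\ge\eps/2$. Since $\psi_x(t')\le2\psi_x(t)+4(t-t')^2$, we get
\[
\eps/2\le2\E[\psi_{\bx}(u(\bx))]+4\En(u)\le4J(u).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Apply Proposition~\ref{prop:est} with $k=\lceil50n^{1/4}/\sqrt\eps\rceil$, and accept if and only if $\bm{\widehat J}\le\eps/10$. Suppose that the estimate is successful. If $f$ is intersecting, then the upward closure of $A$ avoids $B$. Its indicator $g$ has $J(g)=0$, so $\bm{\widehat J}\le\eps/25$. If $f$ is $\eps$-far from intersecting, then $\bm{\widehat J}\ge\eps/8-1/k^2>\eps/10$.
\end{proof}

\subsection{Extension to Tolerant Monotonicity Testing}

\begin{proof}[Proof of Theorem~\ref{thm:tol}]
Let $d$ be the distance from $f$ to monotonicity, and let $\gamma=\eps/2$. Define $h(t)=t^2$ for $|t|\le\gamma$ and $h(t)=2\gamma|t|-\gamma^2$ otherwise. Then $2\gamma|t|-\gamma^2\le h(t)\le2\gamma|t|$ for all $t$. In \eqref{eq:J} take $\eta=0$ and $\psi_x(t)=h(t-f(x))$.

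The monotone Boolean function $g$ closest to $f$ has $J(g)\le2\gamma d$. Conversely, given any $u$, let $v$ be as in Lemma~\ref{lem:poincare}. Rounding $v$ at a uniformly random threshold in $(0,1)$ shows that $\|v-f\|_1\ge d$. Using $t^2\ge2\gamma|t|-\gamma^2$, we get
\[
J(u)\ge\big(2\gamma\|u-f\|_1-\gamma^2\big)+\big(2\gamma\|u-v\|_1-\gamma^2\big)\ge2\gamma d-2\gamma^2 .
\]
With $k=\lceil10n^{1/4}/\gamma\rceil$, Proposition~\ref{prop:est} gives $|\bm{\widehat J}-2\gamma d|\le3\gamma^2$. Output $\bm{\widehat J}/(2\gamma)$.
\end{proof}

\subsection{Extension to an Adaptive One-Sided Tester}

The optimality conditions for $J$ describe an upward flow from $A$ to $B$. An adaptive tester can follow this flow.

\begin{proof}[Proof of Theorem~\ref{thm:adaptive}]
We may assume $\eps\ge n^{-2}$, since otherwise we can read all of $f$. Use \eqref{eq:psi} with $\eta=\eps/(1000\sqrt n)$, and let $u^*$ be the unique minimizer of $J$. Clipping to $[0,1]$ does not increase $J$, so $0\le u^*\le1$. Also, $J(u^*)\le J(0)\le1$.

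\emph{Approximating $u^*$.} By strong convexity, $J(u)-J(u^*)\ge\eta\|u-u^*\|_*^2$. So by Lemma~\ref{lem:solver}, $k=\lceil10/\sqrt\eta\rceil$ steps halve the squared distance to $u^*$. Start from $0$, whose squared distance to $u^*$ is at most $1/\eta$, and restart the method $O(\log n)$ times. This gives a function $u$ with $\|u-u^*\|_*\le\eps/(1000\sqrt n)$. Each value of $u$ costs $n^{O(k\log n)}$ queries.

\emph{The tester.} Give each edge $(x,x+i)$ the flow value $(1+\eta)(D_iu(x))_-$. Start at a uniformly random point. While the current point has positive outgoing flow, move up along an edge chosen with probability proportional to its flow. Reject if the starting point is in $A$ and some visited point is in $B$. Repeat this $O(1/\eps)$ times. The tester rejects only when it has found a violating pair, and it makes the claimed number of queries.

\emph{Soundness.} Let $f$ be $\eps$-far from intersecting. Expanding the identity $\langle\nabla J(u^*),u^*\rangle=0$ gives $\E[\mathbf 1_A(1-u^*)]=J(u^*)$. This is at least $\eps/8$ by Lemma~\ref{lem:far}. By \eqref{eq:grad}, the equation $\nabla J(u^*)=0$ reads
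\[
-(1+\eta)\sum_i\chi_i(D_iu^*)_-=\mathbf 1_A(1-u^*)-\mathbf 1_Bu^*-\eta\Big(u^*+\sum_i\chi_i(D_iu^*)_+\Big).
\]
By \eqref{eq:inf} and Cauchy--Schwarz, $\sum_i\E(D_iu^*)_+\le\sqrt n+\sqrt{n\En(u^*)}\le2\sqrt n$. So the last term has $L^1$ norm at most $3\eps/1000$. Replacing $u^*$ by $u$ on the left changes that side by at most $2\sqrt n\|u-u^*\|_*\le2\eps/1000$ in $L^1$, and turns it into the net outflow of our flow. Hence
\[
\mathrm{out}-\mathrm{in}=\mathbf 1_A(1-u^*)-\mathbf 1_Bu^*+e,\qquad\|e\|_1\le\eps/100 .
\]
Put $\sigma=\mathbf 1_A(1-u^*)+e_+$ and $\tau=\mathbf 1_Bu^*+e_-$, so that $\mathrm{in}+\sigma=\mathrm{out}+\tau$.

For the analysis, inject mass $\sigma(x)$ at each point $x$. Of the mass present at $x$, absorb the fraction $\tau(x)/(\tau(x)+\mathrm{out}(x))$, and move the rest up in proportion to the flow. By induction on $|x|$, every edge carries exactly its flow value, and mass $\tau(x)$ is absorbed at $x$. So at most $2^n\eps/100$ mass is absorbed outside $B$. Of the mass $\mathbf 1_A(1-u^*)$, therefore, at least $2^n(\eps/8-\eps/100)$ reaches $B$. Since $\mathbf 1_A(1-u^*)\le1$, and since removing absorption only lengthens the walks, each walk of the tester rejects with probability at least $\eps/10$.
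\end{proof}

\subsection{A $2^{O(\sqrt{n\log(1/\eps)})}$ Upper Bound for One-Sided Non-adaptive Testers}\label{sec:one}

Let $L=2\ln(1/\eps)+1$. If $L>n/4$ we can read all of $f$, so assume that $\delta:=\sqrt{L/n}\le1/2$. Let $\nu$ be the distribution of the following pair: the first point is uniform, and the second is obtained from it by changing each $0$ to a $1$ independently with probability $\delta$. Theorem~\ref{thm:one} follows by checking $O(e^{4\sqrt{nL}})$ pairs drawn from $\nu$, thanks to the next proposition.

\begin{proposition}\label{prop:pairs}
If $f$ is $\eps$-far from intersecting, then its set $V$ of violating pairs has $\nu(V)\ge e^{-4\sqrt{nL}}$.
\end{proposition}

Let $H$ denote entropy in nats. In the rest of this subsection, $(\bx,\by)$ is drawn from the distribution $\pi$ on $V$ that maximizes
\[
H(\bx,\by)+2n\big(H(\bx)+H(\by)\big).
\]
Compare $\pi$ with the uniform distribution on the pairs from Fact~\ref{fact:match}. Since $H(\bx,\by)\le2n$, we get
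\begin{equation}\label{eq:marg}
H(\bx)+H(\by)\ge2n\ln2-L .
\end{equation}
The distribution $\pi$ is positive on all of $V$. Indeed, mixing in an unused pair with small weight $s$ would gain $s\ln(1/s)-O(s)$ in the first term, and by concavity it would lose only $O(s)$ in the others. By Lagrange multipliers, $\pi(x,y)$ is then proportional on $V$ to $(\Pr[\bx=x]\Pr[\by=y])^{-2n}$. Hence
\[
\pi(x,y)=\alpha(x)\beta(y)\mathbf 1\{x\le y\}
\]
for some nonnegative functions $\alpha$ and $\beta$ supported in $A$ and $B$ respectively.

Give each element of $\by\setminus\bx$ an independent uniform arrival time in $[0,1]$. Let $\bz_t$ consist of $\bx$ and the elements that have arrived by time $t$. Then $\Pr[\bz_t=z]=a_t(z)b_t(z)$, where
\[
a_t(z)=\sum_{x\le z}\alpha(x)t^{|z\setminus x|},\qquad b_t(z)=\sum_{y\ge z}\beta(y)(1-t)^{|y\setminus z|}.
\]
Let $\Phi(t)=\E\ln a_t(\bz_t)$ and $\Psi(t)=\E\ln b_t(\bz_t)$. These functions are continuous on $[0,1]$, and they satisfy
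\begin{equation}\label{eq:ent}
\Phi(t)+\Psi(t)=-H(\bz_t),\qquad\Psi(1)-\Psi(0)=-H(\by\mid\bx).
\end{equation}

For $0<t<1$ the support of $\bz_t$ does not depend on $t$, and neither does the support of $b_t$. For $z$ in the support of $\bz_t$, let $r_i(z)=b_t(z+i)/b_t(z)$ if $i\notin z$, and let $r_i(z)=0$ if $i\in z$. Inside expectations, $r_i$ stands for $r_i(\bz_t)$. Let $\kappa(r)=r\ln r-r$, with $\kappa(0)=0$, and let $\ell=\E|\by\setminus\bx|$.

\begin{lemma}\label{lem:convex}
For $0<t<1$ we have
\[
\E\sum_ir_i=\ell,\qquad\Psi'(t)=\E\sum_i\kappa(r_i),\qquad\Psi''(t)\ge\E\sum_ir_i^2,\qquad\Phi''(t)\ge0 .
\]
\end{lemma}

\begin{proof}
Dots denote derivatives in $t$. We have $\dot a_t(z)=\sum_{i\in z}a_t(z-i)$ and $\dot b_t(z)=-\sum_{i\notin z}b_t(z+i)$. So for any function $\varphi_t(z)$ that is differentiable in $t$,
\begin{equation}\label{eq:gen}
\frac d{dt}\E\varphi_t(\bz_t)=\E\Big[\dot\varphi_t(\bz_t)+\sum_jr_j\big(\varphi_t(\bz_t+j)-\varphi_t(\bz_t)\big)\Big],
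\end{equation}
where terms with $r_j=0$ are omitted. The first identity follows by taking $\varphi_t(z)=|z|$, since $\E|\bz_t|=\E|\bx|+t\ell$. The second follows by taking $\varphi_t=\ln b_t$.

For distinct $i,j\notin z$ we have $b_t(z+i+j)/b_t(z)=r_j(z)r_i(z+j)$, and also $r_i(z+i)=0$. The quotient rule therefore gives
\[
\dot r_i(z)=-\sum_jr_j(z)\big(r_i(z+j)-r_i(z)\big).
\]
Apply \eqref{eq:gen} to $\varphi_t=\kappa(r_i)$. Points with $r_i(z)=0$ contribute nothing, because there $r_i(z+j)=0$ too. On the remaining points we obtain
\[
\frac d{dt}\E\kappa(r_i)=\E\sum_jr_j\Big[\kappa(r_i(\bz_t+j))-\kappa(r_i)-\kappa'(r_i)\big(r_i(\bz_t+j)-r_i\big)\Big].
\]
Every bracket is nonnegative since $\kappa$ is convex, and the bracket with $j=i$ equals $r_i$. This proves the bound on $\Psi''$. Complementing all points and reversing time exchanges the roles of $\Phi$ and $\Psi$, so $\Phi''\ge0$.
\end{proof}

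\begin{proof}[Proof of Proposition~\ref{prop:pairs}]
Let $\omega(t)=\min(t,1-t)$ and $h=\Phi+\Psi$. By Lemma~\ref{lem:convex}, \eqref{eq:ent}, \eqref{eq:marg} and the bound $H(\bz_{1/2})\le n\ln2$,
\[
\int_0^1\omega(t)\,\E\sum_ir_i^2\,dt\le\int_0^1\omega(t)h''(t)\,dt=h(0)+h(1)-2h(1/2)\le L .
\]
The inequality $\ln s\le s-1$ gives $\kappa(r)\le r\ln\lambda+r^2/\lambda-2r$ for every $\lambda>0$. We apply it with $\lambda=\delta/\omega(t)$. Since $\int_0^1\ln(1/\omega(t))\,dt=1+\ln2<2$, we get
\[
-H(\by\mid\bx)=\int_0^1\Psi'(t)\,dt\le\ell\ln\delta+L/\delta .
\]
For $x\le y$ we have $\nu(x,y)\ge2^{-n}\delta^{|y\setminus x|}e^{-2\delta n}$. Also $n\ln2-H(\bx)\le L$ by \eqref{eq:marg}. Therefore
\[
\E\ln\frac{\pi(\bx,\by)}{\nu(\bx,\by)}\le n\ln2-H(\bx)-H(\by\mid\bx)+\ell\ln\frac1\delta+2\delta n\le L+\frac L\delta+2\delta n\le4\sqrt{nL}.
\]
By Jensen's inequality, $\nu(V)=\E[\nu(\bx,\by)/\pi(\bx,\by)]\ge e^{-4\sqrt{nL}}$.
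\end{proof}

\section{Upper Bound for Testing Union-Closed Families}

\subsection{The Tester}

Let $F=f^{-1}(1)$, write $\duc(f)$ for the distance from $f$ to union-closedness, and fix an integer $k\ge1$. For a point $w$, define
\[
\gap(w)=\min\{|w\setminus x|:x\in F,\ x\le w\},\qquad N(w)=\{x\in F:x\le w,\ |w\setminus x|\le k\},
\]
with $\min\emptyset=\infty$. We use three notions.
\begin{itemize}
\item A point $w$ is \emph{clean} if $N(w)$ is union-closed.
\item A point $z$ is \emph{safe} if every $w\ge z$ with $|w\setminus z|\le k+1$ is clean.
\item A point $z$ is \emph{covered} if every $w\ge z$ with $|w\setminus z|\le k$ has $\gap(w)<k$.
\end{itemize}
If $w$ is not clean, then there is a violating triple of locality at most $2k$ within distance $k$ of $w$. If $w$ is clean and $\gap(w)\le k$, then $N(w)$ has a largest element $m(w)$, and $|w\setminus m(w)|=\gap(w)$. Moreover,
\begin{equation}\label{eq:mono}
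\text{if $w$ and $w+j$ are clean and $\gap(w)<k$, then $m(w)\le m(w+j)$,}
\end{equation}
because $m(w)\in N(w+j)$.

\begin{claim}\label{cl:few}
At most $2^{n-k}$ safe points of $F$ are not covered.
\end{claim}

\begin{proof}
Let $x$ be such a point, and choose $w\ge x$ with $|w\setminus x|\le k$ and $\gap(w)\ge k$. Then $|w\setminus x|=k$, and $x$ is the only member of $F$ in $[x,w]$. Every $u\in[x,w]$ is clean and has $x\in N(u)$. So $m(u)\in F\cap[x,u]$, which means that $m(u)=x$. The subcubes $[x,w]$ belonging to different points $x$ are therefore disjoint, and each has $2^k$ points.
\end{proof}

\begin{claim}\label{cl:up}
If $z$ is safe and covered and $j\notin z$, then $z+j$ is covered.
\end{claim}

\begin{proof}
Suppose that some $w\ge z+j$ with $|w\setminus(z+j)|\le k$ has $\gap(w)\ge k$. Since $z$ is covered, $|w\setminus z|=k+1$. All points of $[z,w]$ are clean, and all of them except $w$ have gap less than $k$. Hence $\gap(w)=k$, and by \eqref{eq:mono} the map $m$ is monotone on $[z,w]$.

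Let $s=w\setminus m(w)$, which has $k$ elements, and let $u=z\cup s\in[z,w]$. Since $m(u)\le m(w)$, the set $m(u)$ is disjoint from $s$. Thus $\gap(u)=|u\setminus m(u)|\ge k$. But $|u\setminus z|\le k$, which contradicts the assumption that $z$ is covered.
\end{proof}

\begin{lemma}\label{lem:uc}
If $W$ is the set of points that are not safe, then $\duc(f)\le2^{-k}+3n^2|W|/2^n$.
\end{lemma}

\begin{proof}
For $i\in[n]$, let $R_i$ be the set of safe, covered points $z$ with $i\in m(z)$. By Claim~\ref{cl:up} and \eqref{eq:mono}, if $z\in R_i$ and $z+j$ is safe, then $z+j\in R_i$. So $R_i$ violates at most $n|W|$ edges. By Fact~\ref{fact:edge}, there is an upward-closed family $U_i$ with $|R_i\triangle U_i|\le2n|W|$.

Let $G$ consist of the nonempty sets $z$ such that $z\in U_i$ for every $i\in z$, together with $\emptyset$ if $\emptyset\in F$. This family is union-closed. Indeed, if $x,y\in G$ and $i\in x\cup y$, say $i\in x$, then $x\in U_i$ and so $x\cup y\in U_i$.

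Now let $z$ be a nonempty safe point outside $\bigcup_i(R_i\triangle U_i)$. Then $z\in G$ if and only if $z\in R_i$ for all $i\in z$. This holds if and only if $z$ is covered and $m(z)=z$, that is, if and only if $z$ is covered and $z\in F$. By Claim~\ref{cl:few}, $|F\triangle G|\le2^{n-k}+(1+2n^2)|W|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uc}]
Let $k=\lceil\log(2/\eps)\rceil$. The tester samples $\lceil20n^2/\eps\rceil$ uniform points and queries the Hamming ball of radius $2k+1$ around each of them. It rejects if and only if it sees a violating triple.

If $\duc(f)\ge\eps$, then by Lemma~\ref{lem:uc} each sample is unsafe with probability at least $\eps/(6n^2)$. The ball around an unsafe point contains a violating triple, so the tester rejects with probability at least $9/10$. The number of queries is $O(n^2/\eps)\binom n{\le2k+1}=(2n/\log(1/\eps))^{O(\log(1/\eps))}$.
\end{proof}

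\subsection{The Locality of Violating Triples}

\begin{proof}[Proof of Theorem~\ref{thm:loc}]
Let $k=\lfloor\log(1/\eps)\rfloor+1$. If $f$ has no violating triple of locality at most $2k$, then every point is clean. Lemma~\ref{lem:uc} then gives $\duc(f)\le2^{-k}<\eps$. This proves the first statement.

For the second, let $k=\lfloor\log(1/\eps)\rfloor-3\ge2$. Choose $2^{k-2}$ disjoint blocks of $2k$ coordinates, and split block $j$ into halves $s_j$ and $t_j$. Call block $j$ \emph{active} in $x$ if $x\supseteq s_j$ or $x\supseteq t_j$. Set $f(x)=1$ in the following two cases only:
\begin{itemize}
\item at least two blocks are active in $x$;
\item exactly one block $j$ is active in $x$, and $x\cap(s_j\cup t_j)\in\{s_j,t_j\}$.
\end{itemize}
In a violating triple $(x,y,x\cup y)$, the union has at most one active block. So $x$ and $y$ have the same unique active block $j$, and they restrict on it to $s_j$ and $t_j$ in some order. The locality is thus at least $2k\ge2\log(1/\eps)-8$.

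On the other hand, take any block $j$ and any setting of the remaining coordinates in which no block is active. Filling block $j$ with $s_j$, $t_j$ and $s_j\cup t_j$ gives a violating triple, and all these triples are disjoint. By a union bound, at least half of the settings have no active block. Hence $\duc(f)\ge2^{k-2}\cdot2^{-2k}\cdot\frac12=2^{-k-3}\ge\eps$.
\end{proof}

\section{Lower Bounds for Small $\eps$}

We adapt the hard distributions of \cite{CDLNS}. In place of their Talagrand DNF we use the middle layer of the control variables, in the spirit of \cite{PRW}. This costs a factor of $\sqrt n$ in distance, which is harmless for small $\eps$.

In each construction, a uniformly random set $I$ of \emph{action} variables of a prescribed size is hidden, and the set $C$ of remaining variables forms the \emph{control} variables. A control string $c\in\zo^C$ is \emph{central} if $|c|=\lfloor|C|/2\rfloor$. An $\Omega(1/\sqrt n)$ fraction of control strings are central.

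The yes-functions will always have the property, and the no-functions will be $\eps$-far from it with probability $1-o(1)$. Given $I$, the answers to a fixed set of queries will be identically distributed in the two cases unless some pair of queries is \emph{bad}. If each fixed pair is bad with probability at most $p$ over $I$, then Yao's principle gives a lower bound of $\Omega(p^{-1/2})$ queries.

\begin{proof}[Proof of Theorem~\ref{thm:lb}(a)]
Set aside two selector bits. Split the other $n-2$ variables into $I$ and $C$, where $|I|=a$ is the largest even integer not exceeding $(n-2)/2$. Call an action string \emph{low} if its weight is at most $a/2-K$, and \emph{high} if its weight is at least $a/2+K$. The low strings have density $\Omega(e^{-O(K^2/a)})$ for $K\le a/8$, by the standard lower bound on binomial tails. So we can choose an integer $K=\Theta(\sqrt{n\log(1/\eps)})$ for which this density is $\Omega(\eps^{0.01})$.

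Draw an independent uniform bit $\bm b_c$ for each central $c$. Let $\sigma=0$ in the yes-case and $\sigma=1$ in the no-case. The function is $1$ exactly at the following points:
\begin{itemize}
\item $(x,0,1)$, where $x_C$ is central, $x_I$ is low, and $\bm b_{x_C}=1$;
\item $(\overline y,1,0)$, where $y_C$ is central, $y_I$ is high, and $\bm b_{y_C}=\sigma$.
\end{itemize}
Two points of the same kind share a selector bit. Two points of different kinds are disjoint if and only if $x\le y$, which forces $x_C=y_C$. So the yes-functions are intersecting.

The containment graph between levels $w$ and $a-w$ of the action cube is regular, so it has a perfect matching. In the no-case, each $c$ with $\bm b_c=1$ therefore contributes one pair of disjoint members for each low string, and no two of these pairs share a point. With probability $1-o(1)$ the distance is $\Omega(\eps^{0.01}/\sqrt n)\ge\eps$.

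Call two queries $(x,0,1)$ and $(\overline y,1,0)$ bad if $x_C=y_C$, $x_I$ is low, and $y_I$ is high. If there is no bad pair, then each $\bm b_c$ affects queries of only one kind, and the answer distribution does not depend on $\sigma$. A bad pair has $|x\triangle y|\ge2K$ and $x\triangle y\subseteq I$. Hence $p\le2^{-2K}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lb}(b)]
Let $|I|=a=\lfloor\frac14\log(1/\eps)\rfloor$, so that $2\le a\le n/4$. The function is $1$ when the control string lies above the central layer, and $0$ when it lies below. For each central $c$, independently draw a uniform $\bm r_c\in\zo^I$. In the yes-case, the only accepted action string is $\bm r_c$. In the no-case, a fair coin decides whether $\bm r_c$ and $\overline{\bm r_c}$ are both accepted or nothing is accepted.

The union of two distinct central strings lies above the central layer, so the yes-functions are union-closed. In the no-case, each central $c$ independently contains a violating triple with probability at least $1/4$. With probability $1-o(1)$ the distance is $\Omega(2^{-a}/\sqrt n)\ge\eps$.

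Call two queries $x,y$ bad if $x\triangle y=I$, so that $p\le1/\binom na\le(a/n)^a$. Suppose that there is no bad pair. Then, in both cases, at most one query with a given central control string is accepted, and each such query is accepted with probability $2^{-a}$. Different control strings are independent, so the two answer distributions agree.
\end{proof}

\section{Discussion: Does Adaptivity Make These Properties Easy?}\label{sec:disc}

One gap remains for non-adaptive testers, namely the logarithmic factor for two-sided testing of intersectingness when $\eps>n^{-0.51}$. In Theorem~\ref{thm:two} the number of iterations already equals the exponent in (L1), up to a constant. The loss comes entirely from the polynomial branching in each iteration. For tolerant monotonicity testing, the dependence on $\eps$ is also open: the exponent in Theorem~\ref{thm:tol} grows as $1/\eps$, while the exponent in the lower bound of \cite{CDLNSb} grows as $1/\sqrt\eps$.

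Much less is known about adaptive testers. All of the lower bounds discussed here for the two properties rely on non-adaptivity, and Theorem~\ref{thm:adaptive} shows that at least one of them is false without it.

\begin{question}
Can intersectingness, or union-closedness, be tested adaptively with $\mathrm{poly}(n,1/\eps)$ queries?
\end{question}

\begin{thebibliography}{CDLNS24b}
\small
\bibitem[AR94]{AR} N.~Alon and Y.~Roichman. Random Cayley graphs and expanders. \emph{Random Structures \& Algorithms}, 1994.
\bibitem[CDLNS24a]{CDLNS} X.~Chen, A.~De, Y.~Li, S.~Nadimpalli, and R.~A. Servedio. Testing intersecting and union-closed families. \emph{ITCS}, 2024. arXiv:2311.11119.
\bibitem[CDLNS24b]{CDLNSb} X.~Chen, A.~De, Y.~Li, S.~Nadimpalli, and R.~A. Servedio. Mildly exponential lower bounds on tolerant testers for monotonicity, unateness, and juntas. \emph{SODA}, 2024.
\bibitem[FF25]{FF} Y.~Fei and R.~Ferreira Pinto Jr. On the spectral expansion of monotone subsets of the hypercube. arXiv:2505.02685, 2025.
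\bibitem[Fer24]{Fer} R.~Ferreira Pinto Jr. Directed isoperimetry and monotonicity testing: a dynamical approach. arXiv:2404.17882, 2024.
\bibitem[GGLRS00]{GGLRS} O.~Goldreich, S.~Goldwasser, E.~Lehman, D.~Ron, and A.~Samorodnitsky. Testing monotonicity. \emph{Combinatorica}, 2000.
\bibitem[HP24]{HP} I.~Haviv and M.~Parnas. Testing intersectingness of uniform families. arXiv:2404.11504, 2024.
\bibitem[Kar17]{Kar} I.~Karpas. Two results on union-closed families. Preprint, 2017.
\bibitem[KMS18]{KMS} S.~Khot, D.~Minzer, and M.~Safra. On monotonicity testing and Boolean isoperimetric-type theorems. \emph{SIAM Journal on Computing}, 2018.
\bibitem[L\'eo16]{Leo} C.~L\'eonard. Lazy random walks and optimal transport on graphs. \emph{Annals of Probability}, 2016.
\bibitem[LV23]{LV} J.~Lange and A.~Vasilyan. Agnostic proper learning of monotone functions: beyond the black-box correction barrier. \emph{FOCS}, 2023.
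\bibitem[Nai26]{Nai} P.~Naik. Quantum copy complexity of testing monotonicity and other properties. arXiv:2611.33340, 2026.
\bibitem[Nes83]{Nes} Y.~Nesterov. A method for solving the convex programming problem with convergence rate $O(1/k^2)$. \emph{Doklady Akademii Nauk SSSR}, 1983.
\bibitem[NP24]{NP} S.~Nadimpalli and S.~Patel. Optimal non-adaptive tolerant junta testing via local estimators. \emph{STOC}, 2024.
\bibitem[PR07]{PR} M.~Parnas and D.~Ron. Approximating the minimum vertex cover in sublinear time and a connection to distributed algorithms. \emph{Theoretical Computer Science}, 2007.
\bibitem[PRW22]{PRW} R.~K.~S. Pallavoor, S.~Raskhodnikova, and E.~Waingarten. Approximating the distance to monotonicity of Boolean functions. \emph{Random Structures \& Algorithms}, 2022.
\bibitem[PY26]{PY} D.~Palit and Y.~Yoshida. Submodularity is barely testable. arXiv:2611.02374, 2026.
\bibitem[Sam20]{Sam} P.-M. Samson. Entropic curvature on graphs along Schr\"odinger bridges at zero temperature. arXiv:2003.05179, 2020.
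\end{thebibliography}

\end{document}
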